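# Compactness of embedded self-shrinkers without area bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We remove the area hypothesis from the Colding–Minicozzi compactness theorem, without assuming properness in its place. The main step is to show that a complete embedded self-shrinker in $\mathbb R^3$ with finite genus and countably many ends is proper. In every dimension $n\ge3$, we bound the entropy of a properly embedded self-shrinker by a sublinear power of its Morse index. For $3\le n\le 6$, this gives smooth compactness under an index bound alone.

## 1. Introduction

A hypersurface $\Sigma^n\subset\mathbb R^{n+1}$ is a *self-shrinker* if $H=\frac12\langle x,\nu\rangle$. Unless stated otherwise, shrinkers are smooth, connected and without boundary. *Embedded* means injectively immersed, and *complete* refers to the induced metric. Neither word includes properness. Put

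$$d\mu=e^{-|x|^2/4}\,d\mathcal H^n,\qquad \mathcal L=\Delta-\tfrac12\langle x,\nabla\,\cdot\,\rangle,\qquad L=\mathcal L+|A|^2+\tfrac12 .$$

The *entropy* of a proper shrinker is $\lambda(\Sigma)=(4\pi)^{-n/2}\mu(\Sigma)$. Its *index* $\operatorname{ind}(\Sigma)$ is the index of the form $-\int\phi L\phi\,d\mu$ on $C_c^\infty(\Sigma)$. An open subset of $\Sigma$ is *stable* if this form is nonnegative on functions supported in it.

### Previous results

Colding and Minicozzi [CM1] proved smooth compactness for complete embedded shrinkers in $\mathbb R^3$ with finite topology, genus at most $g$, and

$$\mathcal H^2(\Sigma\cap B_r(x_0))\le Vr^2\quad\text{for all }x_0,\ r. \tag{1}$$

They suggested that compactness should hold without (1). The best later results that I know are the following.

* Ding and Xin [DX] removed (1) for closed shrinkers of bounded diameter, using an eigenvalue estimate. Brendle and Tsiamis [BT] extended that estimate to properly embedded shrinkers. With their extension, the argument of [DX] removes (1) *provided properness is assumed*. I claim no novelty for this deduction, which is recalled in Section 4. Properness is itself equivalent to (1) holding for some $V$ [DX, CZ].
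* Sun and Wang [SW] showed that, under an entropy bound, the genus is preserved in the limit and the number of ends is bounded.
* Barbosa, Sharp and Wei [BSW] proved smooth compactness for $2\le n\le6$ under bounds on both the index and the Gaussian volume.

### New results

**Theorem A.** *Let $\Sigma\subset\mathbb R^3$ be a complete embedded self-shrinker of genus at most $g$ with at most countably many ends. Then $\Sigma$ is proper, $\lambda(\Sigma)\le 4g+12$, and (1) holds with $V=16\pi e^{1/4}(g+3)$.*

*Every sequence of such shrinkers has a subsequence converging smoothly on compact sets, with multiplicity one, to a properly embedded self-shrinker of genus at most $g$.*

Thus (1) can be deleted from the theorem of [CM1], and the entropy hypothesis can be deleted from [SW]. In particular, the number of ends of a complete embedded shrinker of finite topology is bounded in terms of its genus alone.

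**Theorem B.** *Let $n\ge3$. Every properly embedded self-shrinker $\Sigma^n\subset\mathbb R^{n+1}$ satisfies*

$$\lambda(\Sigma)\le C_n\operatorname{ind}(\Sigma)^{1/(n-1)}\quad\text{if }3\le n\le6,$$

$$\lambda(\Sigma)\le C_n\operatorname{ind}(\Sigma)^{2/n}\quad\text{if }n\ge5 .$$

**Corollary C.** *For $3\le n\le6$ and every $I$, the properly embedded self-shrinkers in $\mathbb R^{n+1}$ of index at most $I$ form a compact set for smooth convergence on compact subsets.*

The first bound in Theorem B uses the stable Bernstein theorems. The second does not, and it holds in the dimensions where those theorems fail. For $n\le6$, Sun, Wang and Zhou [SWZ] constructed shrinkers of index at most $k$ with entropy of order $k^{1/(n+1)}$. So for $3\le n\le 6$ the optimal exponent lies between $1/(n+1)$ and $1/(n-1)$.

I do not determine the optimal exponent, and I do not treat non-proper surfaces with uncountably many ends. The properness theorem of Meeks, Pérez and Ros for minimal surfaces in $\mathbb R^3$ [MPR2] also has a countability hypothesis.

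### Methods

The new ingredient for Theorem A is a Frankel-type lemma for shrinkers with very small boundary (Lemma 1). We combine it with the theory of embedded minimal disks, following the approach to Calabi–Yau problems in [CM4, MR].

The new ingredient for Theorem B is a separation function defined by touching ellipsoids (Lemma 5). It modifies the inscribed radius of Andrews [An] and Brendle [Br], whose differential inequality contains an error term $|A|^2$. For our function there is no error wherever the separation is small compared with the radius of curvature. Niu [Ni] recently combined the inscribed radius with a tube volume estimate in another problem. The covering argument in Section 6 uses the stability radius, as in Song [So].

## 2. Results used

We write $A=\nabla\nu$ and $\vec H=-H\nu=-\frac12x^\perp$. On a shrinker (see [CM2, Sections 3, 5 and 10]),

$$\nabla H=\tfrac12Ax^T,\qquad \Delta\nu=\nabla H-|A|^2\nu,\qquad \mathcal L|x|^2=2n-|x|^2,\qquad \mathcal LA=(\tfrac12-|A|^2)A, \tag{2}$$

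$$\Big(1+\frac2{n+1}\Big)|\nabla|A||^2\le|\nabla A|^2+\frac{2n}{n+1}|\nabla H|^2. \tag{3}$$

**(F1) Volume growth** ([DX]; [CM2, Lemma 7.10]). A proper shrinker has $M:=\mu(\Sigma)<\infty$ and $\int|x|^2d\mu=2nM$. Its Gaussian area is maximized at the standard center and scale, so
$$\mathcal H^n(\Sigma\cap B_r(x_0))\le e^{1/4}Mr^n\quad\text{for all }x_0,\ r.$$

**(F2) Poincaré inequality** [BT]. On a properly embedded shrinker, $\int f^2d\mu\le4\int|\nabla f|^2d\mu$ whenever $f\in W^{1,2}(\mu)$ and $\int f\,d\mu=0$.

**(F3) Embedded minimal disks.** In a homogeneously regular three-manifold $N$, there are positive constants $r_0,\delta_0,\varepsilon_0,C$ with the following properties for $r\le r_0$.

(a) *Chord-arc estimate* ([CM4]; [MR, Theorem 13], restated in [MPR1, Section 2]). Let $D$ be a compact embedded minimal disk whose injectivity radius function equals the distance to $\partial D$. If $\operatorname{dist}_D(p,\partial D)>r$, then the component of $D\cap B_N(p,\delta_0r)$ through $p$ is a disk with boundary in $\partial B_N(p,\delta_0r)$.

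(b) *One-sided curvature estimate* ([CM3, Corollary 0.4]; see [MR] for three-manifolds). Suppose two disjoint compact embedded minimal disks in $\overline B_N(z,r)$ have boundary in $\partial B_N(z,r)$ and both meet $B_N(z,\varepsilon_0r)$. Then their second fundamental forms are bounded by $C/r$ in $B_N(z,\varepsilon_0r)$.

Shrinkers in $\mathbb R^3$ are minimal for $\hat g=e^{-|x|^2/4}\delta_{ij}$. On any bounded set this metric agrees with a homogeneously regular one, so (F3) applies there.

**(F4) Stable Bernstein theorem** ([CL], [CLMS], [Ma], [HLW] for $n=3,4,5,6$ respectively). For these $n$, every complete two-sided stable minimal immersed hypersurface in $\mathbb R^{n+1}$ is flat.

Finally, a locally semiconvex function is twice differentiable almost everywhere, and the singular part of its Hessian is nonnegative. An almost everywhere lower bound for $\mathcal L$ of such a function therefore holds weakly. The same applies to upper bounds for semiconcave functions.

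## 3. Properness

In this section $n=2$.

**Lemma 1.** *Fix $y\in\mathbb R^3$ and $\delta>0$. There is no sequence of pairwise disjoint, properly embedded shrinkers with boundary, $D_i$, such that $\partial D_i\subset B_{\varepsilon_i}(y)$ with $\varepsilon_i\to0$, and $D_i\not\subset\overline B_\delta(y)$.*

*Proof.* Suppose there is one. Put $r=|x-y|$ and $h=(|y|+1)/2$, so that $|H|\le h$ in $B_1(y)$. Decrease $\delta$ so that $\delta\le1$ and $h\delta\le\frac12$. Fix $a\ge8$ with $B_1(y)\subset\{|x|^2<a\}$, and set
$$m_i=\mu\big(D_i\cap\{r\ge\delta/2,\ |x|^2\le a+1\}\big).$$
Constants below do not depend on $i$.

*Step 1: a cutoff with small energy.* For a compactly supported Lipschitz function $\zeta$ vanishing on $(-\infty,a]$, (2) gives
$$\int_{D_i}\zeta(|x|^2)(|x|^2-4)\,d\mu=4\int_{D_i}\zeta'(|x|^2)|x^T|^2\,d\mu .$$
Let $\zeta$ rise linearly to $1$ on $[a,a+1]$, equal $1$ on an arbitrarily long interval, and then decrease. This gives
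$$\mu(D_i\cap\{|x|^2\ge a+1\})\le Cm_i. \tag{4}$$
Since $D_i\not\subset\overline B_\delta(y)$, it follows that $m_i>0$.

Let $\chi(r)$ be smooth and nondecreasing, equal to $0$ for $r\le\varepsilon_i$ and to $1$ for $r\ge2\varepsilon_i$. Put $V(t)=\int_{D_i\cap B_t(y)}\chi\,d\mathcal H^2$. We have $\operatorname{div}_{D_i}(\chi\cdot(x-y))\ge2\chi$, so the divergence theorem gives
$$2V\le tV'+htV\quad\text{for almost every }t\le\delta .$$
Hence $e^{ht}t^{-2}V(t)$ is nondecreasing. In particular $V(\delta/2)\le V(\delta)/2$, so $V(\delta)\le 2(V(\delta)-V(\delta/2))\le Cm_i$. Therefore
$$V(t)\le Cm_it^2\qquad(t\le\delta). \tag{5}$$

For small $\rho>0$, let $\phi$ vanish on $\{r\le\rho^2\}$ and increase logarithmically to $1$ at $r=\rho$. Let it equal $1$ from there out to $|x|^2=a+1$, and then decrease to $0$ with slope $\rho$. By (4) and (5), once $2\varepsilon_i<\rho^2$,
$$\int_{D_i}|\nabla\phi|^2d\mu\le Cm_i\big(|\log\rho|^{-1}+\rho^2\big).$$
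Fix $\rho$ so small that, for all large $i$,
$$\int_{D_i}|\nabla\phi|^2d\mu\le\frac{m_i}{16},\qquad\int_{D_i}\phi^2d\mu\ge m_i. \tag{6}$$

*Step 2: the distance to the next surface.* Every $D_i$ meets a fixed compact set. After passing to a subsequence, the functions $\operatorname{dist}(\cdot,D_i)$ converge locally uniformly. Thus $d=\operatorname{dist}(\cdot,D_{i+1})|_{D_i}$ tends to zero uniformly on bounded sets. It is positive and locally semiconcave. For large $i$ and $x\in D_i$ near $\operatorname{supp}\phi$, every nearest point $x'\in D_{i+1}$ is an interior point, and $d(x)|x'|\le\frac12$.

Suppose $d$ is twice differentiable at such a point $x$. The vector $z=x-x'$ is normal to $D_{i+1}$. Choose orthonormal tangent bases $e_j$ at $x$ and $e_j'$ at $x'$ with $e_2=e_2'$ and $c:=\langle e_1,e_1'\rangle\in[0,1]$. Then $|\nabla d|^2=1-c^2$.

Put $b=(1+c)/2$. Move $x$ and $x'$ along geodesics with velocities $e_j$ and $be_j'$. Then $|z|^2$ is an upper support for $d^2$. Summing second derivatives and adding the drift term gives
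$$\begin{aligned}\mathcal L\frac{d^2}2&\le\sum_j|e_j-be_j'|^2+\langle z,\vec H(x)-b^2\vec H(x')\rangle-\tfrac12\langle z,x^T\rangle\\&=(1-b^2)\big(2-\tfrac12\langle z,x'\rangle\big)-\frac{d^2}2 .\end{aligned}$$
Since $1-b^2=\frac14(1-c)(3+c)\le\frac34|\nabla d|^2$, this is at most $\frac74|\nabla d|^2-\frac12d^2$. Hence, weakly,
$$\mathcal L\log d\le-\tfrac12-\tfrac14|\nabla\log d|^2 .$$
Testing with $\phi^2$ gives
$$\frac12\int_{D_i}\phi^2d\mu\le\int_{D_i}\Big(2\phi\langle\nabla\phi,\nabla\log d\rangle-\frac14\phi^2|\nabla\log d|^2\Big)d\mu\le4\int_{D_i}|\nabla\phi|^2d\mu .$$
This contradicts (6). ∎

The next statement is due to Alencar, Silva Neto and Zhou [ANZ]. We include a short proof by the classical harmonic function method.

**Lemma 2.** *A complete, simply connected, immersed shrinker $\Gamma$ in $\mathbb R^3$ carries no positive solution of $Lv=0$.*

*Proof.* A positive solution would give the stability inequality
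$$\int(|A|^2+\tfrac12)\phi^2d\mu\le\int|\nabla\phi|^2d\mu. \tag{7}$$
By completeness, (7) extends to $W=W^{1,2}(\Gamma,\mu)$.

Identify $\Gamma$ conformally with an open subset of $S^2$. For a Lipschitz function $f$ on $S^2$, the integral $\int_\Gamma|\nabla f|^2d\mu$ is at most the Dirichlet energy of $f$ on $S^2$. Let $Z\subset S^2$ consist of the points all of whose neighborhoods have infinite $\mu$-measure.

If $Z\subset\{z_0\}$ for some $z_0$, then logarithmic cutoffs around $z_0$ belong to $W$ and contradict (7).

Otherwise, take a smooth $f$ on $S^2$ equal to $0$ near one point of $Z$ and to $1$ near another. By (7), the Dirichlet energy is coercive on $W$, so it has a minimizer $v$ in $f+W$. Then $\mathcal Lv=0$ and $q:=|\nabla v|\in L^2(\mu)$. Also $v$ is nonconstant, since $f$ differs from no constant by an $L^2(\mu)$ function.

The Bakry–Émery Ricci tensor of $\Gamma$ is $\frac12\mathrm{Id}-A^2$. Bochner's formula therefore gives
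$$\tfrac12\mathcal Lq^2\ge|\nabla q|^2+(\tfrac12-|A|^2)q^2 .$$
Using $\phi q$ in (7) and integrating by parts yields $\int\phi^2q^2d\mu\le\int|\nabla\phi|^2q^2d\mu$ for compactly supported $\phi$. Completeness now forces $q=0$, a contradiction. ∎

**Proposition 3.** *A complete embedded shrinker $\Sigma\subset\mathbb R^3$ with finite genus and at most countably many ends is proper.*

*Proof.* By the classification of surfaces, $\Sigma$ is homeomorphic to $S\setminus\mathcal E$. Here $S$ is a closed surface, and the compact countable set $\mathcal E$ is the space of ends. Call an end $e$ *improper* if some sequence in $\Sigma$ converges to $e$ in $S$ and is bounded in $\mathbb R^3$.

Suppose that $\Sigma$ is not proper, so that improper ends exist. The closure of the set of improper ends is compact and countable. It therefore has an isolated point $e$, which must itself be improper. Choose a coordinate disk $U\subset S$ around $e$ containing no other improper end.

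We will use the following consequence of completeness. If $p_i\to e$, then intrinsic balls of any fixed radius about $p_i$ also converge to $e$, because they are connected and leave every compact subset of $\Sigma$.

*Step 1. If $p_i\to e$ and $(p_i)$ is bounded in $\mathbb R^3$, then the injectivity radii of $(\Sigma,\hat g)$ at $p_i$ are bounded away from zero.*

Suppose not, and pass to a subsequence with $p_i\to y$ in $\mathbb R^3$. By the Gauss equation, the curvature $\hat K$ of $(\Sigma,\hat g)$ is bounded above on bounded subsets of $\mathbb R^3$. Klingenberg's lemma gives simple $\hat g$-geodesic loops $\gamma_i$ at $p_i$ with lengths tending to zero. They bound closed disks $U_i\subset U$ shrinking to $e$. After passing to a subsequence, one of the following holds.

1. No $U_i$ contains $e$, and the $U_i$ are pairwise disjoint. Set $D_i=U_i\cap\Sigma$.
2. We have $e\in U_{i+1}\subset\operatorname{int}U_i$ and $\operatorname{dist}_\Sigma(\gamma_i,\gamma_{i+1})>2$ for all $i$. Set $D_i=(U_{2i}\setminus\operatorname{int}U_{2i+1})\cap\Sigma$.

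The $D_i$ are pairwise disjoint, and their boundaries converge to $y$. They are properly embedded, because their closures in $S$ contain no improper end.

Take $h=(|y|+1)/2$ and $\delta=1/(2h)$. By Lemma 1, $D_i\subset\overline B_\delta(y)$ for all large $i$. Then $D_i$ is compact, so it is a disk in case 1 and an annulus in case 2. The divergence theorem for $x-y$ gives
$$2\mathcal H^2(D_i)\le\delta\operatorname{length}(\partial D_i)+\tfrac12\mathcal H^2(D_i).$$
Thus $\mathcal H^2(D_i)\to0$.

In case 1, Gauss–Bonnet shows that the integral of $\hat K$ over $D_i$ is at least $\pi$. This is impossible, since $\hat K\le C$.

In case 2, $D_i$ contains an intrinsic unit ball, centered at a point $q$ equidistant from the two boundary loops. Let $V(t)$ be the area of the intrinsic ball of radius $t\le 1$ about $q$. The divergence theorem for $x-q$ gives $2V\le tV'+htV$. Hence $V(1)\ge\pi e^{-h}$, again a contradiction.

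*Step 2. A stable limit.* Choose $p_i\to e$, convergent in $\mathbb R^3$, with $\operatorname{dist}_\Sigma(p_i,p_j)\ge i+j$ for $i\ne j$. Fix $R$. For large $i$, the intrinsic balls $B^\Sigma_{R+1}(p_i)$ are pairwise disjoint. By Step 1, the $\hat g$-injectivity radius has a uniform positive lower bound on them.

We claim that $|A|$ is uniformly bounded on the balls $B^\Sigma_R(p_i)$. Otherwise, along a subsequence, there are $q_i\in B_R^\Sigma(p_i)$ with $|A|(q_i)\to\infty$ and $q_i\to z$ in $\mathbb R^3$. By (F3a), the $q_i$ lie in pairwise disjoint disks whose boundaries lie on $\hat g$-spheres of a fixed radius about $q_i$. Intersect these disks with a smaller fixed ball about $z$. By the convex hull property, the components through $q_i$ are again disks. Now (F3b) bounds $|A|(q_i)$, which proves the claim.

A subsequence of the pointed immersions $(\Sigma,p_i)$ therefore converges smoothly to a complete immersed shrinker. Let $\Gamma$ be its universal cover. On each relatively compact domain of $\Gamma$, there are functions $v_i\to0$ whose normal graphs lie in $\Sigma$, within bounded intrinsic distance of $p_i$.

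Since $\Sigma$ is embedded, $v_i-v_{i+1}$ has no zeros on this domain for large $i$. It solves a linear elliptic equation whose coefficients converge to those of $L$. Normalize it to equal $1$ at a fixed point. The Harnack inequality, Schauder estimates and a diagonal argument give a positive solution of $Lv=0$ on $\Gamma$. This contradicts Lemma 2. ∎

## 4. Proof of Theorem A

By Proposition 3, $\Sigma$ is properly embedded, hence orientable. We apply the Yang–Yau argument [YY], as in [DX].

A Riemann surface of finite genus embeds conformally in a closed Riemann surface of the same genus. By Brill–Noether theory, the latter has a nonconstant holomorphic map $\Phi$ to $S^2\subset\mathbb R^3$ of degree at most $(g+3)/2$. The measure $\Phi_*\mu$ is finite and has no atoms. By Hersch's lemma, after a Möbius transformation we have $\int_\Sigma\Phi\,d\mu=0$. Applying (F2) to the components of $\Phi$ gives
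$$\mu(\Sigma)\le4\int_\Sigma|\nabla\Phi|^2d\mu\le32\pi\deg\Phi\le16\pi(g+3).$$
Together with (F1), this proves the entropy and area bounds.

Compactness now follows from [CM1]. Finite topology is a standing convention in that paper, but its proof uses only the bounds on area and genus in balls. ∎

## 5. A separation function

From now on, $\Sigma^n$ is a properly embedded shrinker other than a hyperplane. All constants depend only on $n$. Define
$$k(x,y)=\frac{2\langle x-y,\nu(x)\rangle}{|x-y|^2+\langle x-y,\nu(x)\rangle^2},\qquad\frac1{s(x)}=\sup_{y\in\Sigma\setminus\{x\}}|k(x,y)|,\qquad u=-\log s .$$
Without the second term in the denominator, $s$ would be the two-sided inscribed radius.

The supremum is positive because $\Sigma$ is not a hyperplane. Since $|k(x,y)|\le1/|x-y|$, distant points $y$ do not affect it.

Near the diagonal, take a chart $X$ and write $x=X(p)$, $y=X(p+\varepsilon\omega)$ with $|\omega|=1$. The numerator and denominator of $k$ are $\varepsilon^2$ times smooth functions of $(p,\varepsilon,\omega)$, and the second of these is positive. So $k$ extends smoothly to $\varepsilon=0$. Its value there is $A(v,v)$, where $v$ is the corresponding unit tangent vector.

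Consequently $1/s$ is locally the maximum of a $C^2$-bounded family of functions. Thus $u$ is locally Lipschitz and semiconvex. Moreover, the principal curvatures satisfy
$$|\kappa_i|\le1/s. \tag{8}$$

**Lemma 4.** *For every ball, $\displaystyle\int_{\Sigma\cap B_r(x_0)}\min(s,r)\,d\mathcal H^n\le Cr^{n+1}$.*

*Proof.* The definition of $s$ gives $s(x)|\langle x-y,\nu(x)\rangle|\le|x-y|^2$. Hence, for $0<h<s(x)/2$, the point $x$ is the unique nearest point of $\Sigma$ to $x+h\nu(x)$.

The map $(x,h)\mapsto x+h\nu(x)$ is therefore injective on $\{x\in\Sigma\cap B_r(x_0),\ 0<h<\frac12\min(s,r)\}$. Its Jacobian is at least $2^{-n}$ by (8), and its image lies in $B_{2r}(x_0)$. ∎

**Lemma 5.** *Let $\eta=1/30$. Almost everywhere on $\Sigma$,*
$$\mathcal Lu\ge\tfrac12-Cs^{-2}. \tag{9}$$
*Almost everywhere on $\{s|A|\le\eta\}$,*
$$\mathcal Lu\ge\tfrac12+\tfrac12|\nabla u|^2. \tag{10}$$

*Proof.* Fix a point $x$ where $s$ is twice differentiable.

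**Case 1: the supremum is attained at some $y\ne x$.** Put $z=x-y$, and choose the sign of $\nu$ so that $w=\langle z,\nu(x)\rangle>0$. For nearby pairs of points,
$$s\le Q:=\frac{|z|^2}{2w}+\frac w2,$$
with equality at the given pair.

Write $z=w(\nu+\tau e)$, where $e\in T_x\Sigma$ is a unit vector and $\tau\ge0$. Set
$$t=\frac{\tau^2}2,\qquad\theta=\frac t{1+t},\qquad N=\sqrt{1+t^2},\qquad m=\frac{1+t}N=\big((1-\theta)^2+\theta^2\big)^{-1/2}.$$
Then $s=(1+t)w$, so $w=(1-\theta)s$ and $tw=\theta s$. Along any path of pairs through $(x,y)$, differentiation at that pair gives
$$Q'=\frac{\langle z,z'\rangle}w-tw',\qquad Q''=\frac1w\Big|z'-\frac{w'}wz\Big|^2+\frac{\langle z,z''\rangle}w-tw''. \tag{11}$$

Varying only $y$ shows that the vector
$$\xi:=z/w-t\nu=\tau e+(1-t)\nu$$
is normal to $\Sigma$ at $y$. Note that $\langle\xi,z\rangle=s$. Varying only $x$ gives
$$\nabla s=\xi^T-tAz^T=\tau(e-\theta sAe). \tag{12}$$

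Choose an orthonormal basis $e_1=e,e_2,\dots,e_n$ of $T_x\Sigma$. Then
$$\tilde e_1=\frac{(1-t)e-\tau\nu}N,\qquad\tilde e_i=e_i\quad(i\ge2)$$
is an orthonormal basis of $T_y\Sigma$. For the $i$-th path, move $x$ and $y$ along geodesics with velocities $e_i$ and $\tilde e_i$. Then $z_i'=e_i-\tilde e_i$ and $w_i'=\langle z_i',\nu\rangle+w\tau A(e,e_i)$. Using (2), we obtain
$$\begin{aligned}z_i'-\frac{w_i'}wz&=\delta_{i1}(1-m)e-\tau A(e,e_i)z,\\ \sum_iz_i''&=\vec H(x)-\vec H(y),\\ \sum_iw_i''&=\Big\langle\sum_iz_i'',\nu\Big\rangle+2\Big(1-\frac{1-t}N\Big)A(e,e)+\langle z,\nabla H\rangle-w|A|^2.\end{aligned}$$

Insert these expressions in $\Delta s\le\sum_iQ_i''$. Because $\xi$ is normal at $y$, equations (2) and (12) show that the mean curvature terms and the drift combine as
$$\langle\xi,\vec H(x)-\vec H(y)\rangle-t\langle z,\nabla H\rangle-\tfrac12\langle x,\nabla s\rangle=-\tfrac12\langle\xi,x-y\rangle=-\frac s2 .$$

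Put $a=sA(e,e)$, $\alpha=s|Ae|$ and $\sigma=s|A|$. By (8), $|a|\le\alpha\le\min(1,\sigma)$ and $\sigma\le\sqrt n$. We have
$$\sum_i\Big|z_i'-\frac{w_i'}wz\Big|^2=(m-1)^2+4(m-1)\theta a+2\theta(1+\theta)\alpha^2,$$
and $(1-t)/N=(1-2\theta)m$. Therefore $w(\mathcal Ls+s/2)\le P$, where
$$P=(m-1)^2+\big[(6-4\theta)m-6\big]\theta a+2\theta(1+\theta)\alpha^2+\theta(1-\theta)\sigma^2 .$$
Also, by (12),
$$G:=ws|\nabla u|^2=2\theta(1-2\theta a+\theta^2\alpha^2).$$
Since $\mathcal Lu=-\mathcal Ls/s+|\nabla u|^2$, we conclude that
$$\mathcal Lu\ge\frac12+\frac{G-P}{ws}. \tag{13}$$

Regard $G-P$ as a smooth function of independent variables $(\theta,a,\alpha,\sigma)$ in the compact range above, with $0\le\theta\le1$. At $\theta=1$ it equals $2(1-\alpha^2)\ge0$. Hence $G-P\ge-C(1-\theta)=-Cw/s$, and (13) gives (9).

For (10), note that $0\le m-1\le\min(t,\frac12)$. Considering $t\le\frac12$ and $t\ge\frac12$ separately gives $(m-1)^2\le\frac34\theta$. Also $|(6-4\theta)m-6|\le4$. If $\sigma\le1/30$, then
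$$P\le\theta\big(\tfrac34+4\sigma+5\sigma^2\big)\le\theta(1-2\sigma)\le G/2 .$$
Now (13) gives (10).

**Case 2: the supremum is not attained.** Choose the sign of $\nu$ so that $f:=1/s$ equals the largest principal curvature at $x$. Here $s|A|\ge1$, so only (9) is needed. We follow the treatment of the diagonal in [Br].

Let $E$ be the top eigenspace of $A$ at $x$, and let $v\in E$ be a unit vector. Taylor expansion gives
$$k(x,\exp_x\varepsilon v)=f(x)+\tfrac\varepsilon3(\nabla A)(v,v,v)+O(\varepsilon^2).$$
By maximality, $(\nabla A)(v,v,v)=0$. Since $\nabla A$ is fully symmetric, it vanishes on $E\times E\times E$.

Choose a principal basis with $e_1\in E$. For any nonzero tangent vector field $X$ we have $f\ge A(X,X)/|X|^2$, with equality at $x$ if $X(x)=e_1$. Taking $X$ parallel along geodesics from $x$ gives
$$f_i=\nabla_iA_{11},\qquad f_{ii}\ge\nabla_i\nabla_iA_{11}.$$
In particular, $f_i=0$ when $e_i\in E$.

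Along the geodesic in direction $e_1$, use instead the field $X=e_1+\varepsilon Y$ in a parallel frame, where
$$Y=\sum_{\kappa_i<f}\frac{f_i}{f-\kappa_i}e_i .$$
The Codazzi equation and $f-\kappa_i\le2f$ give
$$f_{11}\ge\nabla_1\nabla_1A_{11}+2\sum_{\kappa_i<f}\frac{f_i^2}{f-\kappa_i}\ge\nabla_1\nabla_1A_{11}+\frac{|\nabla f|^2}f .$$
By (2), $\mathcal Lf\ge(\frac12-|A|^2)f+|\nabla f|^2/f$. Thus $\mathcal Lu\ge\frac12-|A|^2\ge\frac12-ns^{-2}$. ∎

The next proposition says that large entropy forces a large amount of curvature at small scales. Recall that $M=\mu(\Sigma)$, and fix $R=\sqrt{8n}+8$.

**Proposition 6.** *There are constants $C_1,C$ with the following property. If $s_0:=C_1/M\le1$, then*
$$M\le C\int_{\mathcal B}s^{-2}\,d\mathcal H^n,\qquad\text{where }\ \mathcal B=\{x\in\Sigma\cap B_R:\ s<s_0,\ s|A|>\eta\}.$$

*Proof.* Let $\phi=1$ on $B_{\sqrt{8n}}$, decreasing linearly to $0$ at $\partial B_R$. Then $|\nabla\phi|\le\frac18$. Put $\psi=(1-s/s_0)_+$.

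By (F1), $\mu(\Sigma\setminus B_{\sqrt{8n}})\le M/4$. By Lemma 4,
$$\int_{\Sigma\cap B_R}(1-\psi)\,d\mu\le\frac1{s_0}\int_{\Sigma\cap B_R}\min(s,R)\,d\mathcal H^n\le\frac M4$$
if $C_1$ is large enough. Hence $\int\phi^2\psi\,d\mu\ge M/2$.

On $\{s<s_0\}$ we have $\nabla\psi=(s/s_0)\nabla u$. Test Lemma 5 with $\phi^2\psi$. With all integrals restricted to $\{s<s_0\}$ and taken with respect to $\mu$, this gives
$$\frac12\int\phi^2\psi+\frac12\int_{s|A|\le\eta}\phi^2\psi|\nabla u|^2+\int\phi^2\frac s{s_0}|\nabla u|^2\le2\int\phi\psi|\nabla\phi||\nabla u|+C\int_{\mathcal B}s^{-2}.$$

Where $s|A|\le\eta$, use
$$2\phi\psi|\nabla\phi||\nabla u|\le\tfrac12\phi^2\psi|\nabla u|^2+2|\nabla\phi|^2 .$$
On $\mathcal B$, where $s<s_0\le1$, use
$$2\phi\psi|\nabla\phi||\nabla u|\le\phi^2\frac s{s_0}|\nabla u|^2+\frac{s_0}s|\nabla\phi|^2\le\phi^2\frac s{s_0}|\nabla u|^2+s^{-2}.$$
The terms involving $\nabla u$ are absorbed. What remains is $M/4\le M/32+C\int_{\mathcal B}s^{-2}d\mu$, and $d\mu\le d\mathcal H^n$. ∎

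## 6. Proofs of Theorem B and Corollary C

We may assume that $I=\operatorname{ind}(\Sigma)$ is finite. Cutting off the constant function shows that $I\ge1$. We may therefore also assume that $M$ exceeds any given dimensional constant. In particular, $\Sigma$ is not a hyperplane and Proposition 6 applies.

The index enters only through the fact that at most $I$ pairwise disjoint open subsets of $\Sigma$ can be unstable.

### The case $3\le n\le6$

There is a constant $K$ such that
$$x\in\Sigma\cap B_R,\quad r\le1,\quad\Sigma\cap B_r(x)\text{ stable}\quad\Longrightarrow\quad|A|(x)\le K/r. \tag{14}$$
Otherwise, the usual point selection and rescaling by curvature would produce a complete, two-sided, nonflat limit. The lower-order terms in the shrinker equation and in $L$ disappear under this rescaling. The limit would thus be a stable minimal immersion, contradicting (F4).

For $t=2^{-j}s_0$ with $j\ge0$, let $\mathcal B_t=\mathcal B\cap\{t/2<s\le t\}$. Put $r=Kt/\eta$, which is at most $1$ because $M$ is large. Every $x\in\mathcal B_t$ has $|A|(x)>\eta/t$, so $\Sigma\cap B_r(x)$ is unstable by (14).

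A maximal disjoint family of these balls has at most $I$ members, and the doubled balls cover $\mathcal B_t$. Applying Lemma 4 in each doubled ball gives $\mathcal H^n(\mathcal B_t)\le CIt^n$. Since $n\ge3$, Proposition 6 yields
$$M\le CI\sum_{j\ge0}(2^{-j}s_0)^{n-2}\le CIM^{2-n}.$$
Thus $M^{n-1}\le CI$.

### The case $n\ge5$

We first derive the $L^4$ estimate of Schoen, Simon and Yau [SSY] in our setting. Suppose that $x\in B_R$, $r\le1$, and $\Sigma\cap B_r(x)$ is stable. Let $\phi$ be supported in $B_r(x)$. By (2),
$$\tfrac12\mathcal L|A|^2=|\nabla A|^2+\tfrac12|A|^2-|A|^4 .$$
Testing stability with $\phi|A|$ and integrating by parts gives
$$\int\phi^2\big(|\nabla A|^2-|\nabla|A||^2\big)d\mu\le\int|A|^2|\nabla\phi|^2d\mu .$$
In $B_{R+1}$ we have $|\nabla H|\le C|A|$, so (3) implies
$$\int\phi^2|\nabla|A||^2d\mu\le C\int|A|^2(|\nabla\phi|^2+\phi^2)\,d\mu .$$
By stability, $\int\phi^2|A|^4d\mu$ satisfies a bound of the same form. Take $\phi$ to be the square of a standard cutoff and apply Young's inequality. The Gaussian weight is comparable to $1$ in $B_{R+1}$, so
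$$\int_{\Sigma\cap B_{r/2}(x)}|A|^4d\mathcal H^n\le Cr^{-4}\,\mathcal H^n(\Sigma\cap B_r(x)). \tag{15}$$

Define $\rho(x)=\sup\{r\le1:\Sigma\cap B_r(x)\text{ is stable}\}$, which is positive. For $t=2^{-j}$ with $j\ge0$, let
$$X_t=\{x\in\Sigma\cap B_R:\ t/2<\rho(x)\le t\}.$$
Choose a maximal $t/4$-separated subset $\{x_a\}$ of $X_t$.

This subset has at most $CI$ points. For $t=1$, this holds because $X_t\subset B_R$. For $t\le\frac12$, each $\Sigma\cap B_{2t}(x_a)$ is unstable, and a fixed proportion of these balls can be chosen pairwise disjoint.

The balls $B_{t/2}(x_a)$ also have bounded overlap and lie in $B_{R+1}$. Applying (F1) both to the individual balls and to $B_{R+1}$ gives
$$\sum_a\mathcal H^n(\Sigma\cap B_{t/2}(x_a))\le CM\min(It^n,1).$$
Each $\Sigma\cap B_{t/2}(x_a)$ is stable, and the balls $B_{t/4}(x_a)$ cover $X_t$. Since $n>4$, summing (15) gives
$$\int_{\Sigma\cap B_R}|A|^4d\mathcal H^n\le CM\sum_{j\ge0}2^{4j}\min(I2^{-jn},1)\le CMI^{4/n}.$$

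On $\mathcal B$ we have $s^{-2}\le\eta^{-4}s_0^2|A|^4$. Proposition 6 therefore gives
$$M\le Cs_0^2\,MI^{4/n}\le CM^{-1}I^{4/n}.$$
Thus $M\le CI^{2/n}$, which completes the proof of Theorem B. ∎

### Proof of Corollary C

For $2\le n\le6$, [BSW, Corollary 1.4] gives smooth compactness of the complete embedded shrinkers with index at most $I$ and $\mathcal H^n(\Sigma\cap B_r(x_0))\le\Lambda r^n$ for all $x_0$ and $r$. Theorem B and (F1) supply this bound with $\Lambda=\Lambda(n,I)$. The limit satisfies the same volume bound, so it is proper [CZ]. ∎
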